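\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dMod}{dMod}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{On the Classification of Manifolds with Uniformly Quasiregular Self-Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed oriented manifolds of dimension $n\ge 3$ that carry a uniformly quasiregular self-map of degree at least two. They are the quasiregular quotients of $\R^n$ by crystallographic groups, and the manifolds whose universal cover is a closed rational homology sphere. Outside the second class, every such self-map is a Latt\`es map. This rigidity comes from the duality of conformal moduli of homology classes and needs no dynamics: it holds for any target that receives conformal maps of unbounded degree from a fixed closed manifold. For the second class, we prove that a closed simply connected manifold of dimension at least four which is dominated by $W$ is a branched quotient of a connected sum of copies of $W$. In particular, every simply connected rational homology sphere is quasiregularly elliptic.
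\end{abstract}

\maketitle

\section{Introduction}

In \cite{KP}, Kangasniemi and Prywes introduced a modulus $\dMod_p$ for $k$-dimensional homology classes and proved that it obeys an exact duality. At the exponent $p=n/k$, their modulus depends only on the conformal structure, and this structure may be merely measurable. Measurable conformal structures are exactly what uniformly quasiregular maps preserve. In this paper, we use the extremal forms of the modulus, together with a construction of branched coverings, to decide which closed manifolds admit such maps.

Two classes of closed oriented Riemannian $n$-manifolds $M$ appear in the answer. We call $M$ \emph{rationally spherical} if its universal cover is closed and has the rational homology of $S^n$. We call $M$ a \emph{crystallographic quotient} if there are a discrete cocompact group $\Gamma$ of orientation-preserving isometries of $\R^n$ and a quasiregular map $h\colon\R^n\to M$ whose fibers are the orbits of $\Gamma$. Our main result is the following.

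\begin{theorem}\label{thm:main}
Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $n\ge3$. Then $M$ admits a uniformly quasiregular self-map of degree at least $2$ if and only if $M$ is rationally spherical or a crystallographic quotient.
\end{theorem}

By Bieberbach's theorem, the crystallographic quotients fall into finitely many homeomorphism types in each dimension.

\subsection{Uniformly quasiregular maps}
A continuous map $f$ between oriented Riemannian $n$-manifolds is \emph{$K$-quasiregular} if $f\in W^{1,n}_{\mathrm{loc}}$ and $\abs{Df}^n\le KJ_f$ almost everywhere. A self-map is \emph{uniformly quasiregular} if all of its iterates are $K$-quasiregular for a single $K$. These maps are the counterparts of rational maps in higher dimensions. The problem of classifying the manifolds that support non-injective ones is known as the generalized Lichnerowicz problem \cite{MMP}.

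There are two classical sources of examples. The conformal trap method of Iwaniec and Martin \cite{IMsemi} gives examples on spheres, and Peltonen \cite{Pel} extended it to spherical space forms. The Latt\`es construction \cite{Mayer,AKP} gives examples on crystallographic quotients. With $h$ and $\Gamma$ as above, $f\colon M\to M$ is a \emph{Latt\`es map} if
\[
f\circ h=h\circ A
\]
for a similarity $A$ of ratio greater than $1$ with $A\Gamma A^{-1}\subset\Gamma$.

In the other direction, a manifold with a uniformly quasiregular self-map of degree at least $2$ is \emph{quasiregularly elliptic}, meaning that it receives a non-constant quasiregular map from $\R^n$. Kangaslampi \cite{Kangaslampi} proved the converse for $n=3$. Ellipticity restricts the cohomology, by work of Bonk and Heinonen \cite{BH}, Prywes \cite{Prywes}, and Heikkil\"a and Pankka \cite{HP}. Kangasniemi \cite{Kformal} found a further obstruction in the dynamical setting, which rules out the elliptic manifold $(S^2\times S^2)\#(S^2\times S^2)$.

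Two earlier results are closest to our rigidity theorem. Martin and Mayer \cite{MM} showed that a uniformly quasiregular map of $S^n$, $n\ge3$, is a Latt\`es map if its conical points have positive measure. Kangasniemi and Pankka \cite{KPa} showed that the equilibrium measure is absolutely continuous when $M$ is not a rational homology sphere. We make no assumption on conical points or on the branch set.

\begin{theorem}\label{thm:lattes}
Let $M$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $M$ is not rationally spherical, then every uniformly quasiregular self-map of $M$ of degree at least $2$ is a Latt\`es map.
\item If $M$ is rationally spherical, then $M$ has a uniformly quasiregular self-map of degree at least $2$ that is not a Latt\`es map.
\end{enumerate}
\end{theorem}

The simply connected elliptic $4$-manifolds include the connected sums of up to three copies of $S^2\times S^2$, and those of up to three copies each of $\CP^2$ and $\overline{\CP}{}^2$ \cite{PZ,HP}. Few of them remain in the dynamical setting.

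\begin{cor}\label{cor:four}
A closed simply connected $4$-manifold with a uniformly quasiregular self-map of degree at least $2$ is homeomorphic to $S^4$, $\CP^2$ or $S^2\times S^2$.
\end{cor}

\subsection{Rigidity with differential forms}
Part (1) of Theorem \ref{thm:lattes} follows from a statement that involves no iteration. By a \emph{conformal structure} on a closed manifold we mean a measurable Riemannian metric that is bounded above and below by constant multiples of a smooth one. These are Lipschitz Riemannian metrics in the terminology of \cite{KP}. A non-constant quasiregular map $f\colon(M,g)\to(N,g')$ is \emph{conformal} if $f^*g'$ is a scalar multiple of $g$ almost everywhere. Conformal maps in this sense may branch.

\begin{theorem}\label{thm:degree}
Let $M$ and $N$ be closed, connected, oriented $n$-manifolds with conformal structures, where $n\ge3$ and $N$ is not rationally spherical. Suppose that there are conformal maps $f_j\colon M\to N$ with $\deg f_j\to\infty$. Then $N$ is a crystallographic quotient, and $h\colon\R^n\to N$ can be chosen conformal for the Euclidean structure on $\R^n$.
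\end{theorem}

This is an analogue of the theorem of de Franchis. For Riemann surfaces, holomorphic maps of unbounded degree from a fixed compact surface exist only onto the sphere and the tori.

\subsection{Branched coverings}
Part (2) of Theorem \ref{thm:lattes} requires a quasiregular map from $S^n$ onto an arbitrary rationally spherical manifold. Maps of positive degree have been deformed into branched coverings in dimension three by Edmonds \cite{Edmonds}, and Piergallini and Zuddas \cite{PZ} constructed branched coverings of several basic $4$-manifolds. We prove the following in all dimensions $n\ge4$.

\begin{theorem}\label{thm:cover}
Let $W$ and $M$ be closed, connected, oriented PL $n$-manifolds, where $n\ge4$ and $M$ is simply connected. If there is a map $W\to M$ of positive degree, then for some $a\ge1$ there is a PL branched covering $\#^aW\to M$.

In particular, if $M$ is also a rational homology sphere, then there is a PL branched covering $S^n\to M$.
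\end{theorem}

\subsection{Ideas of the proofs}
Suppose that $N$ has cohomology in a degree $0<k<n$, and let $\omega$ be an extremal form for the conformal modulus of a $k$-dimensional class. Both $\omega$ and the extremal form of the dual class are closed, and conformal maps preserve this property. Pairing the two forms shows that the normalized extremal forms on $M$ form a compact set. Hence the pull-backs of $\abs{\omega}^{n/k}\vol$ under the maps $f_j$, divided by the degree, have a subsequence that converges in $L^1$. This is a non-dynamical form of the absolute continuity found in \cite{KPa}.

The $L^1$-convergence lets us magnify $f_j$ at the scale $(\deg f_j)^{-1/n}$ around a Lebesgue-typical point, without concentration and without loss of the map. At such a point the conformal structure becomes Euclidean. Magnifying at typical points goes back to Sullivan \cite{Sullivan} and Tukia \cite{Tukia} for groups, and to \cite{MM} for uniformly quasiregular maps. The limit is a conformal map $\R^n\to N$, and Liouville's theorem forces its fibers to be the orbits of a group.

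For Theorem \ref{thm:cover}, we take many copies of the given map and move them into general position. Each simplex on which orientation is reversed is then cancelled against a sheet of another copy. This produces a branched covering, at the cost of extra summands $S^1\times S^{n-1}$ in the domain. A monodromy argument shows that every loop in the domain is freely homotopic to one that folds onto an arc. Surgery on such a loop can be performed through branched coverings, as in Montesinos' work in dimension three \cite{Montesinos}, and it removes the extra summands.

\subsection*{Structure of this paper}
Section \ref{sec:qr} collects the facts on quasiregular maps that we use. Section \ref{sec:forms} treats extremal forms, and Section \ref{sec:blowup} constructs the Euclidean limit. In Section \ref{sec:rigidity}, we prove Theorem \ref{thm:degree} and part (1) of Theorem \ref{thm:lattes}. Section \ref{sec:covers} is independent of the previous ones and proves Theorem \ref{thm:cover}. Section \ref{sec:classification} completes the classification.

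\section{Quasiregular maps and conformal structures}\label{sec:qr}

From now on $n\ge3$, and manifolds are connected and oriented unless we say otherwise. Outside Section \ref{sec:covers} they are smooth and carry a fixed smooth Riemannian metric. The space $\R^n$ has the Euclidean conformal structure.

We use the following standard properties, for which we refer to \cite{Rickman} and \cite{IMbook}. A non-constant quasiregular map $f$ is open, discrete and sense-preserving. It has positive Jacobian almost everywhere and satisfies the change of variables formula. Images and preimages of null sets are null. The \emph{branch set} $B_f$, where $f$ is not a local homeomorphism, is closed, null, and of topological dimension at most $n-2$. Locally uniform limits of $K$-quasiregular maps are quasiregular, and a quasiregular map that extends continuously to an isolated point extends quasiregularly. By Liouville's theorem, in the form due to Gehring and Reshetnyak, a conformal map between domains of $\R^n$ is the restriction of a M\"obius transformation.

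\begin{lemma}\label{lem:facts}
Let $N$ be a closed $n$-manifold.
\begin{enumerate}
\item Suppose that $K$-quasiregular maps $h_j\colon\Omega\to N$, with $\Omega\subset\R^n$ open, fail to be equicontinuous on some compact set. Then along a subsequence there are $v_j\to v\in\Omega$ and $\rho_j\to0$ such that the maps $w\mapsto h_j(v_j+\rho_jw)$ converge locally uniformly to a non-constant quasiregular map $\R^n\to N$.
\item A non-constant quasiregular map $\R^n\to N$ omits only a null set.
\item If $N$ is quasiregularly elliptic, then $\pi_1(N)$ is virtually nilpotent.
\end{enumerate}
\end{lemma}

Part (1) is the rescaling lemma of Zalcman and Miniowitz; see \cite{Miniowitz} and \cite[Section 2]{BH}. Part (2) follows from Poletsky's inequality \cite[Chapter II]{Rickman}. Indeed, the paths from a ball in the image to an omitted compact set of positive measure would have positive modulus, while their maximal lifts tend to infinity and so have modulus zero. Part (3) combines the theorems of Varopoulos \cite[Chapter X]{VSC} and Gromov \cite{Gromov}.

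\begin{lemma}\label{lem:inverse}
Let $h_j\to h$ be a locally uniformly convergent sequence of $K$-quasiregular maps from a domain of $\R^n$ to $N$. Let $U$ be a ball such that $h$ is injective near $\overline U$, and set $V=h(U)$. For large $j$, there are quasiconformal embeddings $\phi_j\colon V\to\R^n$ with $h_j\circ\phi_j=\id$. They converge uniformly to $\phi=(h|_U)^{-1}$, and the symmetric difference of $\phi_j(V)$ and $U$ has measure tending to zero.
\end{lemma}

\begin{proof}
Take a slightly larger ball $U'$ with $h$ injective on $\overline{U'}$. For large $j$, the map $h_j|_{U'}$ has degree $1$ over a neighborhood of $\overline V$. All local indices are positive, so each point of that neighborhood has exactly one preimage in $U'$. This defines $\phi_j$, and uniform convergence follows from the injectivity of $h$ on $\overline{U'}$. Finally, $\phi_j(V)$ eventually contains any given compact subset of $U$ and lies in any given neighborhood of $\overline U$.
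\end{proof}

The next lemma is due to Iwaniec and Martin \cite{IMsemi}; see \cite{Kformal} for its use on manifolds.

\begin{lemma}\label{lem:invariant}
If $f$ is a non-constant uniformly quasiregular self-map of a closed manifold $M$, then $f\colon(M,g)\to(M,g)$ is conformal for some conformal structure $g$.
\end{lemma}

We recall the construction. At almost every $x$, the pull-backs of the smooth metric by the iterates give a bounded sequence in the non-positively curved symmetric space of conformal classes on $T_xM$. One takes $g(x)$ to be the circumcenter of its set of accumulation points. This is invariant because $Df(x)$ pulls back the set at $f(x)$ to the set at $x$.

\section{Extremal forms}\label{sec:forms}

Let $(M,g)$ be a closed $n$-manifold with a conformal structure. Fix $0<k<n$, and let $p=n/k$ and $q=n/(n-k)$. Norms and the Hodge star are taken with respect to $g$. For a $k$-form $\omega\in L^p$, put
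\[
\omega^\vee=\abs{\omega}^{p-2}\star\omega ,
\]
so that $\omega\wedge\omega^\vee=\abs{\omega}^p\vol_g$ and $\norm{\omega^\vee}_q^q=\norm{\omega}_p^p$. We call $\omega$ \emph{extremal} if both $\omega$ and $\omega^\vee$ are weakly closed.

If $c\in H_k(M;\Z)$ is not a torsion class, then the minimizer for $\dMod_p(c)$ is a non-zero extremal form, and $\omega^\vee$ is a multiple of the minimizer for the dual class \cite[Theorems 1.1 and 1.6]{KP}. We only need that a non-zero extremal form exists when $H^k(M;\R)\neq0$. This can also be seen by minimizing the $L^p$-norm in a non-zero de Rham class, since $d\omega^\vee=0$ is the Euler--Lagrange equation.

Let $\mathcal H$ be the harmonic projection for the smooth metric. It has finite rank and is bounded on $L^r$ for $1<r<\infty$. If $\omega\in L^r$ is weakly closed, then $\omega-\mathcal H\omega$ is an $L^r$-limit of smooth exact forms, by the Hodge decomposition \cite{ISS}. Hence, for weakly closed $\omega\in L^p$ and $\zeta\in L^q$ of complementary degrees,
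\begin{equation}\label{eq:pairing}
\int_M\omega\wedge\zeta=\int_M\mathcal H\omega\wedge\mathcal H\zeta .
\end{equation}

\begin{lemma}\label{lem:compact}
Every sequence of extremal $k$-forms $\omega_j$ on $M$ with $\norm{\omega_j}_p=1$ has a subsequence that converges in $L^p$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\mathcal H\omega_j$ and $\mathcal H\omega_j^\vee$ converge. By \eqref{eq:pairing}, the numbers $\int_M\omega_i\wedge\omega_j^\vee$ have a limit as $i,j\to\infty$. Taking $i=j$ shows that the limit is $1$. By H\"older's inequality,
\[
\norm{\omega_i+\omega_j}_p\ge\int_M(\omega_i+\omega_j)\wedge\omega_j^\vee\longrightarrow2 .
\]
Since $L^p$ is uniformly convex, the subsequence is Cauchy.
\end{proof}

\begin{lemma}\label{lem:pullback}
Let $f\colon(M,g)\to(N,g')$ be a conformal map between closed manifolds, and let $\omega$ be an extremal $k$-form on $N$. Then $f^*\omega$ is extremal, and $\abs{f^*\omega}^p\vol_g=f^*(\abs{\omega}^p\vol_{g'})$.
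\end{lemma}

\begin{proof}
Write $f^*g'=\rho^2g$. Then $\abs{f^*\omega}=\rho^k\abs{\omega}\circ f$ and $f^*(\star\omega)=\rho^{n-2k}\star f^*\omega$. As $kp=n$, this gives the stated identity and also $(f^*\omega)^\vee=f^*(\omega^\vee)$.

It also shows that $f^*$ is bounded on $l$-forms in $L^{n/l}$ for $0<l<n$. A weakly closed form in this space is a limit of smooth closed forms, and the pull-back of a smooth closed form by a continuous $W^{1,n}$-map is weakly closed. Taking $l=k$ and $l=n-k$ shows that $f^*\omega$ and $f^*(\omega^\vee)$ are weakly closed.
\end{proof}

\begin{prop}\label{prop:L1}
Let $f_j\colon M\to N$ be conformal maps between closed manifolds, where $N$ is not a rational homology sphere. There is an integrable $n$-form $\lambda\ge0$ on $N$ with $\int_N\lambda=1$ such that a subsequence of $(\deg f_j)^{-1}f_j^*\lambda$ converges in $L^1(M)$.
\end{prop}

\begin{proof}
Choose $0<k<n$ with $H^k(N;\R)\ne0$ and an extremal $k$-form $\omega$ on $N$ of norm $1$. Let $\lambda=\abs{\omega}^p\vol_{g'}$. By Lemma \ref{lem:pullback}, the forms $\omega_j=(\deg f_j)^{-1/p}f_j^*\omega$ are extremal and have norm $1$, and $\abs{\omega_j}^p\vol_g=(\deg f_j)^{-1}f_j^*\lambda$. Now apply Lemma \ref{lem:compact}.
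\end{proof}

\section{The Euclidean limit}\label{sec:blowup}

\begin{prop}\label{prop:blowup}
Let $f_j\colon(M,g)\to(N,g')$ be conformal maps between closed manifolds, with degrees $d_j\to\infty$. Let $\lambda\ge0$ be an $n$-form with $\int_N\lambda=1$, and suppose that $d_j^{-1}f_j^*\lambda$ converges in $L^1(M)$. Then there are a conformal map $h\colon\R^n\to(N,g')$ and a constant $c>0$ such that $h^*\lambda=c\,dv$.
\end{prop}

\begin{proof}
We pass to subsequences without changing notation. Let $\vol_N$ be the smooth volume form, and let $\lambda'=\min(\lambda,\vol_N)$.

\emph{Step 1: choice of the point.} The forms $d_j^{-1}f_j^*\lambda'$ all have the same positive integral. Hence there is a compact cube $Q_0$ in a coordinate chart over which their integrals are at least some $c_0>0$. Let $Q$ be a slightly larger compact cube in the chart. In these coordinates, let $u_j$ and $u_j'$ be the densities of $d_j^{-1}f_j^*\lambda$ and $d_j^{-1}f_j^*\lambda'$, let $u$ be the $L^1$-limit of $u_j$, and regard $g$ as a matrix-valued function. Put $r_j=d_j^{-1/n}$, and for $x\in Q$ define
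\begin{align*}
E_j(x,R)&=\int_{\abs v<R}\bigl(\abs{u_j(x+r_jv)-u(x)}+\abs{g(x+r_jv)-g(x)}\bigr)\,dv,\\
m_j(x)&=\int_{\abs v<1}u_j'(x+r_jv)\,dv .
\end{align*}
Translations are continuous in $L^1$, so $E_j(\cdot,R)\to0$ in $L^1(Q)$ for each $R$. By a diagonal argument, we may assume that for almost every $x\in Q$,
\begin{equation}\label{eq:typical}
E_j(x,R)\to0\quad\text{for all }R .
\end{equation}
Let $\alpha_n$ be the volume of the unit ball. We have $0\le m_j\le E_j(\cdot,1)+\alpha_nu$, so the functions $m_j$ are uniformly integrable. Also $\int_Qm_j\ge\alpha_nc_0$ for large $j$. Therefore $m_j$ does not tend to zero almost everywhere. Fix a point $x$ satisfying \eqref{eq:typical} and a subsequence along which $m_j(x)$ is bounded away from zero. In particular $u(x)>0$.

Define $h_j(v)=f_j(x+r_jv)$ on balls exhausting $\R^n$. These maps are quasiregular with a common constant. After a linear change of the variable $v$, we may assume that $g(x)$ is the identity matrix. Since $d_jr_j^n=1$, we have the following, for some $c,c_1>0$ and some ball $B$:
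\begin{enumerate}
\item[(a)] $h_j^*\lambda\to c\,dv$ in $L^1_{\mathrm{loc}}(\R^n)$;
\item[(b)] $\int_Bh_j^*\vol_N\ge c_1$;
\item[(c)] $h_j$ is conformal for a metric $g_j$ on its domain, where $g_j^{\pm1}$ are uniformly bounded and $g_j$ tends to the Euclidean metric in $L^1_{\mathrm{loc}}$.
\end{enumerate}

\emph{Step 2: convergence.} Suppose that the maps $h_j$ are not equicontinuous on some compact set. Lemma \ref{lem:facts}(1) gives maps $H_j(w)=h_j(v_j+\rho_jw)$ that converge to a non-constant quasiregular map $H\colon\R^n\to N$. By Lemma \ref{lem:facts}(2), the set $H(\R^n\setminus B_H)$ has full measure. So there is a ball $U$, with $H$ injective near $\overline U$, such that $\int_{H(U)}\lambda>0$. By Lemma \ref{lem:inverse}, for large $j$ we have
\[
\int_{H(U)}\lambda\le\int_{2U}H_j^*\lambda=\int_{v_j+\rho_j(2U)}h_j^*\lambda ,
\]
where $2U$ is the concentric ball of twice the radius. The right-hand side tends to zero by (a), a contradiction.

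Thus we may assume that $h_j$ converges locally uniformly to a quasiregular map $h\colon\R^n\to N$. If $h$ were constant, then the Caccioppoli inequality in a chart around its value would give $\int_B\abs{Dh_j}^n\to0$, contrary to (b). So $h$ is not constant.

\emph{Step 3: properties of the limit.} Let $U$ be a ball such that $h$ is injective near $\overline U$, and let $V$, $\phi_j$ and $\phi$ be as in Lemma \ref{lem:inverse}. By (a),
\[
\int_Uh^*\lambda=\int_V\lambda=\int_{\phi_j(V)}h_j^*\lambda\longrightarrow c\abs U .
\]
Since $B_h$ is null, it follows that $h^*\lambda=c\,dv$.

Let $\norm{D\phi_j}$ denote the operator norm from $g'$ to the Euclidean metric. By (c), there are uniformly bounded functions $k_j$ with $k_j\to1$ in $L^1_{\mathrm{loc}}$ such that $\norm{D\phi_j}^n\vol_{g'}\le\phi_j^*(k_j\,dv)$. Hence
\[
\int_V\norm{D\phi_j}^n\vol_{g'}\le\int_{\phi_j(V)}k_j\,dv\longrightarrow\abs U .
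\]
In particular $\phi_j\to\phi$ weakly in $W^{1,n}(V)$. The left-hand side is a convex and continuous functional on $W^{1,n}(V)$, so it is weakly lower semicontinuous. We obtain
\[
\int_V\norm{D\phi}^n\vol_{g'}\le\abs U=\int_V\phi^*dv .
\]
Pointwise we have $\phi^*dv\le\norm{D\phi}^n\vol_{g'}$, with equality only where $D\phi$ is a multiple of an isometry. So $\phi$ is conformal. Hence $h$ is conformal almost everywhere.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

In this section, $N$ is a closed manifold with a conformal structure.

\begin{lemma}\label{lem:lift}
Let $h_1,h_2\colon\R^n\to N$ be conformal, and suppose that $h_1$ has no limit at infinity. Let $x_i\notin B_{h_i}$ satisfy $h_1(x_1)=h_2(x_2)$. Then there is an orientation-preserving similarity $\gamma$ with $\gamma(x_1)=x_2$ and $h_1=h_2\circ\gamma$.
\end{lemma}

\begin{proof}
Composing $h_1$ with the local inverse of $h_2$ at $x_2$ gives a conformal map between Euclidean domains. By Liouville's theorem, it agrees near $x_1$ with a M\"obius transformation $\gamma$. Let
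\[
\Omega=\R^n\setminus\bigl(\{\gamma^{-1}(\infty)\}\cup B_{h_1}\cup\gamma^{-1}(B_{h_2})\bigr).
\]
The removed set is closed and has dimension at most $n-2$, so $\Omega$ is connected and dense.

Consider the set of points of $\Omega$ near which $h_1=h_2\circ\gamma$. It is open and non-empty. If $x\in\Omega$ lies in its closure, then $h_1(x)=h_2(\gamma x)$. Let $\psi$ be the local inverse of $h_2$ at $\gamma x$. On a ball around $x$, the map $\psi\circ h_1$ is M\"obius and agrees with $\gamma$ on an open subset, so it equals $\gamma$. The set is therefore closed in $\Omega$. By connectedness and continuity, $h_1=h_2\circ\gamma$ on $\R^n\setminus\{\gamma^{-1}(\infty)\}$.

If $\gamma(\infty)\neq\infty$, then $h_1$ has the limit $h_2(\gamma(\infty))$ at infinity. Hence $\gamma$ fixes $\infty$ and is a similarity.
\end{proof}

\begin{lemma}\label{lem:group}
Let $h\colon\R^n\to N$ be conformal with no limit at infinity. Let $\Gamma$ be the group of orientation-preserving isometries $\gamma$ with $h\circ\gamma=h$. Then $\Gamma$ is discrete, and its orbits are the fibers of $h$.
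\end{lemma}

\begin{proof}
The group $\Gamma$ is closed, and its orbits are discrete because the fibers of $h$ are. So it contains no one-parameter subgroup and is discrete.

Suppose that $h(x)=h(y)$ with $x,y\notin B_h$. Lemma \ref{lem:lift} gives a similarity $\gamma$ with $\gamma x=y$ and $h\circ\gamma=h$. If $\gamma$ were not an isometry, then $\gamma$ or $\gamma^{-1}$ would contract $\R^n$ to a point, and $h$ would be constant. So $\gamma\in\Gamma$.

Now let $h(x)=h(y)$ with $x,y$ arbitrary. Since $h$ is open and $h(B_h)$ is null, there are $x_i\to x$ and $y_i\to y$ outside $B_h$ with $h(x_i)=h(y_i)$. Then $y_i=\gamma_ix_i$ with $\gamma_i\in\Gamma$. The $\gamma_i$ lie in a compact set, so one element $\gamma$ occurs infinitely often, and $y=\gamma x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Suppose first that $N$ is not a rational homology sphere. Propositions \ref{prop:L1} and \ref{prop:blowup} give a conformal map $h\colon\R^n\to N$ with $h^*\lambda=c\,dv$ and $c>0$. If $h$ had a limit at infinity, it would extend to a quasiregular map of $S^n$. This map would have finite degree, contradicting $\int_{\R^n}h^*\lambda=\infty$. So Lemma \ref{lem:group} applies.

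The map $h$ is injective on a measurable fundamental domain $F$ of $\Gamma$, whence $c\abs F\le\int_N\lambda=1$. By Bieberbach's structure theorem, a discrete group of Euclidean isometries acts cocompactly on some invariant affine subspace \cite[Chapter 3]{Wolf}. As $\abs F$ is finite, this subspace is $\R^n$. Thus $\Gamma$ is cocompact. The image of $h$ is then compact and open, so it is all of $N$.

In general, we claim that $N$ has a finite cover $\pi\colon\hat N\to N$ that is not a rational homology sphere. If $\pi_1(N)$ is finite, the universal cover will do. Suppose that $\pi_1(N)$ is infinite. The maps $f_j$ are quasiregular with a common constant, and they are not equicontinuous because their degrees are unbounded. By parts (1) and (3) of Lemma \ref{lem:facts}, $\pi_1(N)$ is virtually nilpotent. An infinite finitely generated nilpotent group has positive first Betti number, which proves the claim.

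Let $s$ be the degree of $\pi$. Each $f_j$ lifts to a map $M_j\to\hat N$, where $M_j$ is a connected cover of $M$ with at most $s$ sheets. There are finitely many such covers, so we may assume that $M_j$ does not depend on $j$. The lifts are conformal for the pulled-back structures and have degree at least $s^{-1}\deg f_j$. The first case gives a conformal map $\hat h\colon\R^n\to\hat N$ that is invariant under a cocompact group. The map $h=\pi\circ\hat h$ is conformal, non-constant and periodic, so it has no limit at infinity. Lemma \ref{lem:group} now finishes the proof, since the group of $h$ contains that of $\hat h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattes}(1)]
Let $f\colon M\to M$ be uniformly quasiregular with $\deg f\ge2$. By Lemma \ref{lem:invariant}, all iterates of $f$ are conformal for one conformal structure. Theorem \ref{thm:degree} provides a conformal map $h\colon\R^n\to M$ whose fibers are the orbits of a discrete cocompact group $\Gamma$. We may take $\Gamma$ to be the group in Lemma \ref{lem:group}.

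The map $f\circ h$ is conformal, non-constant and periodic. Choose $x_1\notin B_{f\circ h}$ with $f(h(x_1))\notin h(B_h)$, and choose $x_2$ with $h(x_2)=f(h(x_1))$. Lemma \ref{lem:lift} gives a similarity $A$ with $f\circ h=h\circ A$. For $\gamma\in\Gamma$, we have
\[
h\circ A\gamma A^{-1}=f\circ h\circ\gamma A^{-1}=f\circ h\circ A^{-1}=h,
\]
so $A\Gamma A^{-1}\subset\Gamma$. Counting the preimages of a generic point gives $\deg f=[\Gamma:A\Gamma A^{-1}]=t^n$, where $t$ is the ratio of $A$. Hence $t>1$.
\end{proof}

\section{Branched coverings of simply connected manifolds}\label{sec:covers}

In this section, manifolds and maps are piecewise linear. We use general position, the disk theorem and regular neighborhoods as in \cite{RS}. A map between oriented $n$-manifolds is \emph{non-degenerate} if it is injective on each simplex of some triangulation. An $n$-simplex is then \emph{positive} or \emph{negative} according to whether its orientation is preserved or reversed. A \emph{branched covering} between closed manifolds is a non-degenerate map with no negative simplices. When it is simplicial, it is a covering over the complement of the $(n-2)$-skeleton.

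\subsection{Removing the negative simplices}
Let $f\colon V\to M$ be non-degenerate, where $V$ is closed and possibly disconnected. Let $\sigma,\sigma'\subset V$ be disjoint $n$-balls that $f$ maps homeomorphically onto the same ball, reversing orientation on $\sigma$ and preserving it on $\sigma'$. To \emph{cancel} $\sigma$ against $\sigma'$ is to remove their interiors and identify the boundary points that have the same image.

The result is a closed oriented manifold, and $f$ descends to it. If the balls lie in different components, these are replaced by their connected sum and the degrees add. Otherwise, one component acquires a summand $S^1\times S^{n-1}$ and its degree is unchanged.

\begin{prop}\label{prop:negative}
Suppose that there is a map $W\to M$ of degree $d>0$ between closed $n$-manifolds. Then there is a branched covering $V\to M$ of degree at least $d$, where $V$ is the connected sum of $a\ge1$ copies of $W$ and $r\ge0$ copies of $S^1\times S^{n-1}$.
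\end{prop}

\begin{proof}
\emph{Step 1: a good sheet.} By general position, we may take the map to be non-degenerate and simplicial. Over a ball in the interior of an $n$-simplex of $M$, there are $d$ more positive sheets than negative ones. Cancel each negative sheet against a positive one, and then shrink the ball slightly. We obtain a non-degenerate map $f\colon W_0\to M$ and a ball $B\subset M$ whose preimage consists of $d$ positive sheets. Here $W_0$ is the connected sum of $W$ and copies of $S^1\times S^{n-1}$. Fix one sheet $B'$ over $B$. All negative simplices map into $Z=M\setminus\intr B$.

\emph{Step 2: colors.} Triangulate so that $f$ is simplicial. Let $L_m$ be the $m$-fold edgewise subdivision \cite{EG} of the triangulation of $M$, and let $K_m$ be its pull-back to $W_0$. The mesh of $L_m$ tends to zero, while the number of simplices at a vertex is bounded independently of $m$. So there is a number $C$, independent of $m$, such that the negative $n$-simplices of $K_m$ can be colored with $C$ colors in such a way that distinct simplices of the same color have disjoint images.

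\emph{Step 3: moving the copies.} Let $s=n(n+1)(C+1)$. We claim that there are orientation-preserving homeomorphisms $\psi_1,\dots,\psi_s$ of $M$ such that no point lies in more than $n$ of the sets $Z_i=\psi_i(Z)$.

By general position, there are $s$ triangulations of $M$ such that no $n+1$ of their $(n-1)$-skeleta have a common point. The same holds for small open neighborhoods $O_i$ of these skeleta. The set $M\setminus O_i$ lies in a finite union of disjoint balls, and hence in the interior of a single ball. The disk theorem gives $\psi_i$ taking $B$ onto that ball. Then $Z_i\subset O_i$, which proves the claim.

Next, choose a finite open cover $\mathcal U=\mathcal U_0\cup\dots\cup\mathcal U_n$ of $M$ in which the members of each $\mathcal U_l$ are pairwise disjoint, and each member meets at most $n$ of the sets $Z_i$. One can take the open vertex stars in the barycentric subdivision of a fine triangulation. Fix $m$ so large that every simplex of $L_m$ is mapped by every $\psi_i$ into a member of $\mathcal U$.

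Let $W_1,\dots,W_s$ be copies of $W_0$, triangulated by $K_m$, and put $f_i=\psi_i\circ f\colon W_i\to M$. Let $B_i'\subset W_i$ be the copy of $B'$.

\emph{Step 4: choosing partners.} Split $\{1,\dots,s\}$ into sets $I_0,\dots,I_n$, each of size $n(C+1)$. Let $U\in\mathcal U_l$. There are at most $nC$ pairs $(i,\kappa)$ in which $Z_i$ meets $U$ and $\kappa$ is a color. There are at least $nC$ indices $j\in I_l$ with $U\subset\intr\psi_j(B)$. So we can assign such an index $j(U,i,\kappa)$ to each pair, injectively for each fixed $U$.

Let $\sigma\subset W_i$ be a negative $n$-simplex of color $\kappa$. Choose $U(\sigma)\in\mathcal U$ containing $f_i(\sigma)$. As $f_i(\sigma)\subset Z_i$, the index $j=j(U(\sigma),i,\kappa)$ is defined. Let $\sigma'\subset\intr B_j'$ be the ball that $f_j$ maps onto $f_i(\sigma)$. It is disjoint from all negative simplices.

The balls $\sigma'$ are also pairwise disjoint. Indeed, suppose that $\sigma'$ meets $\tau'$. They lie in the same $W_j$, so $U(\sigma)$ and $U(\tau)$ belong to the same family $\mathcal U_l$. These two sets meet, so they are equal. By injectivity, $\sigma$ and $\tau$ lie in the same copy and have the same color. Since their images meet, $\sigma=\tau$.

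\emph{Step 5: cancellation.} In the disjoint union of the $W_i$, cancel the negative simplices $\sigma$ against their partners $\sigma'$, one at a time. One cancellation identifies only points of $\partial\sigma$ with points of $\partial\sigma'$. So the remaining balls stay embedded and keep the disjointness properties of Step 4, and the process can continue. At the end no negative simplices are left. Any component of the resulting manifold has the required form.
\end{proof}

\subsection{Removing the handles}
Let $F\colon V\to M$ be a branched covering. A point of $M$ is \emph{simple} if $F$ is a local homeomorphism at all of its preimages but one, and at that preimage $F$ is locally equivalent to the product of $\id_{\R^{n-2}}$ and a double branched covering of the plane. The following perturbation is familiar in low dimensions \cite{BE}.

\begin{lemma}\label{lem:simple}
Every branched covering $F\colon V\to M$ can be replaced by one of the same degree that is a covering outside a subpolyhedron $\Sigma\subset M$, where all points of $\Sigma$ outside a subpolyhedron of dimension at most $n-3$ are simple, and $\Sigma$ is a locally flat submanifold of codimension $2$ near them.
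\end{lemma}

\begin{proof}
Make $F$ simplicial. For an $(n-2)$-simplex $\rho$ of $V$ or $M$, let $D_\rho$ be its dual $2$-cell in the barycentric subdivision. The joins $\partial\rho*D_\rho$ cover the manifold and have disjoint interiors.

If $\rho'$ lies over $\rho$, then $F$ on $\partial\rho'*D_{\rho'}$ is the join of a homeomorphism $\partial\rho'\to\partial\rho$ and a branched covering $D_{\rho'}\to D_\rho$. Replace the latter by a branched covering of disks that agrees with it near the boundary and has only branch points of index $2$. Do this so that all the branch points, for all $\rho'$, have distinct images. Taking joins defines the new map. It agrees with $F$ near $\partial(\partial\rho'*D_{\rho'})\setminus\partial\rho'$. We let $\Sigma$ be the union of the $(n-3)$-skeleton of $M$ and the cones $\partial\rho*b$, where $b\in D_\rho$ is a new branch value.
\end{proof}

Let $F$ and $\Sigma$ be as in the lemma. An \emph{admissible arc} is an arc in $M$ that joins two simple points of $\Sigma$, misses $\Sigma$ otherwise, and whose two lifts from the branch point over one end both terminate at the branch point over the other end. These two lifts form a circle in $V$, which we call the \emph{double} of the arc.

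\begin{lemma}\label{lem:loops}
Suppose that $M$ is simply connected and $\deg F\ge3$. Given finitely many free homotopy classes of unoriented loops in $V$, there are disjoint admissible arcs whose doubles represent them.
\end{lemma}

\begin{proof}
Let $\tilde V\to V$ be the universal cover, with deck group $\Phi$. Over $M\setminus\Sigma$, the composition $\tilde V\to M$ is a connected covering. Let $X$ be its fiber over a base point $y$. The monodromy group acts transitively on $X$ and commutes with the free action of $\Phi$. There are $\deg F\ge3$ orbits of $\Phi$ in $X$.

Take a path from $y$ to a simple point of $\Sigma$ that misses $\Sigma$ otherwise. If its lifts from distinct points $u,v\in X$ have the same endpoint, we call $\{u,v\}$ an \emph{edge}. In that case $\Phi u\neq\Phi v$. The loop that follows the path, circles $\Sigma$ once and returns acts on $X$ by exchanging $\varphi u$ and $\varphi v$ for all $\varphi\in\Phi$, and by fixing all other points. As $M$ is simply connected, general position shows that such loops generate $\pi_1(M\setminus\Sigma,y)$. Therefore the edges make $X$ a connected graph. The set of edges is invariant under $\Phi$ and under monodromy. Applying the exchange that belongs to $\{v,w\}$ to the edge $\{u,v\}$, we obtain the following rule:
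\begin{equation}\label{eq:triangle}
\text{if $\{u,v\}$ and $\{v,w\}$ are edges and $\Phi u\ne\Phi w$, then $\{u,w\}$ is an edge.}
\end{equation}

We claim that any two points $u,v$ in different orbits form an edge. First, \eqref{eq:triangle} and $\Phi$-invariance show that the quotient graph on $X/\Phi$, which is connected, is complete. So each point of $X$ has a neighbor in every other orbit. Let $u=u_0,\dots,u_l=v$ be a shortest path. By \eqref{eq:triangle} and minimality, $\Phi u_i=\Phi u_{i+2}$ for all $i$, so the path meets only two orbits. Let $w$ be a neighbor of $u_0$ in a third orbit. By \eqref{eq:triangle} and induction, $w$ is adjacent to every $u_i$. Applying \eqref{eq:triangle} to $u,w,v$ proves the claim.

Now let $\varphi\in\Phi$, and fix $u,v$ in different orbits. Take paths that realize the edges $\{u,v\}$ and $\{u,\varphi v\}$, and join them at $y$. This gives a path between two simple points. Its two relevant lifts to $V$ form a loop, and this loop lifts to a path in $\tilde V$ from $v$ through $u$ to $\varphi v$. Hence the loop represents $\varphi$ or its inverse. Finally, since $n\ge3$, finitely many such paths can be made into disjoint arcs by general position, moving their endpoints slightly within $\Sigma$.
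\end{proof}

\begin{lemma}\label{lem:surgery}
Let $\gamma$ be the double of an admissible arc. There is a manifold $V'$, obtained from $V$ by surgery on $\gamma$ with some framing, and a branched covering $V'\to M$ that agrees with $F$ outside a small regular neighborhood of $\gamma$.
\end{lemma}

\begin{proof}
Let $U$ be a small regular neighborhood of the arc that respects $\Sigma$. The pair $(U,U\cap\Sigma)$ is the boundary connected sum of two unknotted ball pairs of codimension $2$, taken away from the smaller balls. The component $T$ of $F^{-1}(U)$ that contains $\gamma$ is a regular neighborhood of $\gamma$. It is the double cover of $U$ branched along both balls of $U\cap\Sigma$.

Let $\tau$ be the involution of $D^2\times D^{n-1}$ that reflects one coordinate in each factor. The quotient map of $S^1\times D^{n-1}$ by $\tau$ is a double cover of the same ball pair, as one sees by cutting $S^1$ into two invariant arcs. So we may identify $F\colon T\to U$ with this quotient map.

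On the sphere
\[
\partial(D^2\times D^{n-1})=(S^1\times D^{n-1})\cup(D^2\times S^{n-2}),
\]
the involution $\tau$ is a rotation through the angle $\pi$, and its quotient is a sphere. Hence $(D^2\times S^{n-2})/\tau$ is the closed complement of a ball in a sphere, and so is a ball. Its boundary is $\partial U$, and coning identifies it with $U$ relative to the boundary. Replace $T$ by $D^2\times S^{n-2}$, and map the latter to $U$ by the quotient map. This map has the same sign on all $n$-simplices. The sign is positive because it has the same boundary values as $F|_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Replacing $W$ by $W\#W\#W$, we may assume that the given map has degree at least $3$. Proposition \ref{prop:negative} and Lemma \ref{lem:simple} give a branched covering $F\colon V\to M$ of degree at least $3$, where $V$ is the connected sum of $\#^aW$ and $r$ copies of $S^1\times S^{n-1}$. By Lemma \ref{lem:loops}, there are disjoint admissible arcs whose doubles are homotopic to the $r$ circles $S^1\times\{\mathrm{pt}\}$. Applying Lemma \ref{lem:surgery} to these arcs gives a branched covering $V'\to M$.

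It remains to identify $V'$. Since $n\ge4$, homotopic embeddings of a closed $1$-manifold in $V$ are ambient isotopic. We may thus assume that each surgery removes one half $S^1\times D^{n-1}$ of a summand $S^1\times S^{n-1}$. That summand is the double of $S^1\times D^{n-1}$, so any homeomorphism of the removed half induces one of the other half with the same boundary values. Therefore the surgery turns the summand into $(S^1\times D^{n-1})\cup(D^2\times S^{n-2})=S^n$, whatever the framing. Hence $V'=\#^aW$.

If $M$ is a simply connected rational homology sphere, then the rational Hurewicz theorem gives a map $S^n\to M$ of positive degree. Taking $W=S^n$ proves the last statement.
\end{proof}

\section{The classification}\label{sec:classification}

\begin{proof}[Proof of Theorem \ref{thm:lattes}(2)]
Let $M$ be rationally spherical, and give it a smooth triangulation. There is a PL branched covering of the universal cover of $M$ by $S^n$. This follows from Theorem \ref{thm:cover} if $n\ge4$, and from Perelman's proof of the Poincar\'e conjecture if $n=3$. So there is a PL branched covering $P\colon S^n\to M$. By Alexander's theorem \cite{Alexander}, there is also a PL branched covering $Q\colon M\to S^n$ of degree at least $2$. Both are continuous and restrict to orientation-preserving smooth embeddings on the simplices of smooth triangulations. Hence both are quasiregular.

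We now use the conformal trap method, following \cite{IMsemi,MP}. The map $G=Q\circ P$ has degree $d\ge2$ and is a local diffeomorphism outside a closed null set $Y$. Choose $x_0\notin Y\cup G(Y)$ with $G(x_0)\ne x_0$, and let $x_1,\dots,x_d$ be the preimages of $x_0$. There is an orientation-preserving diffeomorphism $\psi$ of $S^n$, fixing $x_0,\dots,x_d$, such that $G_1=G\circ\psi$ is an isometry near each of these points.

Let $B$ be a round open ball around $x_0$, so small that $G_1(\overline B)$ misses $\overline B$ and $G_1$ is a local isometry near $\overline B\cup G_1^{-1}(\overline B)$. Let $\iota$ be an orientation-preserving M\"obius transformation taking $S^n\setminus B$ onto $\overline B$, and put $\varphi=\iota\circ G_1$. Then $\varphi$ is conformal near $\overline B\cup G_1^{-1}(B)$. It maps $\overline B$ into $B$, and it maps $S^n\setminus G_1^{-1}(B)$ into $\overline B$. So every orbit contains at most one point at which $\varphi$ is not conformal, and $\varphi$ is uniformly quasiregular.

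Define $f=P\circ\psi\circ\iota\circ Q\colon M\to M$. It has degree $d$, and
\[
f^j=P\circ\psi\circ\varphi^{j-1}\circ\iota\circ Q .
\]
Thus $f$ is uniformly quasiregular. On $\overline B$, the map $\varphi$ is a M\"obius transformation with image in $B$. So the images of the open set $(\iota\circ Q)^{-1}(B)$ under $f^j$ have diameters tending to zero. The iterates of a Latt\`es map eventually take every non-empty open set onto $M$, so $f$ is not a Latt\`es map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:lattes}, it only remains to produce a self-map of a crystallographic quotient $h\colon\R^n\to M$. This is the usual Latt\`es construction. Let $L$ be the translation lattice of $\Gamma$, and let $m=[\Gamma:L]$. As in \cite{ES}, averaging the translation parts over $\Gamma/L$ gives a choice of origin for which they all lie in $m^{-1}L$. Then $A(x)=(m+1)x$ satisfies $A\Gamma A^{-1}\subset\Gamma$.

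For any quasiregular $h$ whose fibers are the orbits of $\Gamma$, and any such similarity $A$, the equation $f\circ h=h\circ A$ defines a uniformly quasiregular map $f$; see \cite[Section 21.4]{IMbook} and \cite[Section 2]{AKP}. Its degree is $(m+1)^n\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
If $b_2(M)\le1$, then the smooth manifold $M$ is homeomorphic to $S^4$ or $\CP^2$ by Freedman's theorem \cite{Freedman}. Suppose that $b_2(M)\ge2$. By Theorem \ref{thm:main}, $M$ is homeomorphic to $\R^4/\Gamma$.

We use Armstrong's theorem \cite{Armstrong}: if a discrete group acts properly on a simply connected manifold with simply connected quotient, then it is generated by elements that have fixed points. Thus $\Gamma$ is generated by its point stabilizers $\Gamma_x$. The cone over $S^3/\Gamma_x$ is a manifold, so $S^3/\Gamma_x$ is simply connected. Hence $\Gamma_x$ is generated by elements with fixed points on $S^3$. It follows that $\Gamma$ is generated by non-trivial rotations about affine $2$-planes.

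The space $H^2(M;\R)$ is the space of constant $2$-forms fixed by $\Gamma$. In adapted coordinates, the constant $2$-forms fixed by one such rotation are spanned by $dx_1\wedge dx_2$ and $dx_3\wedge dx_4$. As $b_2(M)\ge2$, all the generators fix this same span. Its only decomposable elements are the multiples of the two given forms. So each generator acts on just one factor of $\R^4=\R^2\times\R^2$, and $\Gamma=\Gamma_1\times\Gamma_2$. Therefore $M$ is a product of two closed simply connected surfaces, that is, $M$ is homeomorphic to $S^2\times S^2$.
\end{proof}

\end{document}
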